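\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sym}{sym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cs}{\mathrm C^*}
\newcommand{\A}{\mathsf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\cH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fA}{\mathfrak A}

\title[Ideals and representations of topological full groups]{Simple quotients and ideals of $\mathrm C^*$-algebras of topological full groups}
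\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a minimal, essentially principal, second countable ample groupoid over the Cantor set. We prove that every unitary representation of the alternating full group $\A(G)$ weakly contains the trivial representation, the regular representation, or the canonical representation in $\Cs_r(G)$. Hence $\Cs(\A(G))$ has at most three simple quotients. For Thompson's group $V$ they are $\C$, $\mathcal O_2$ and $\Cs_r(V)$.

We also describe, in terms of symmetric powers of $\Cs(G)$, the representations of $\A(G)$ and of the topological full group $[[G]]$ which do not weakly contain the regular one. As an application, we determine all ideals of $\Cs(\A(G))$ when $\A(G)$ is amenable. They form a single chain.
\end{abstract}
\maketitle

\section{Introduction}

The topological full group $[[G]]$ of an ample groupoid $G$ has two evident non-trivial unitary representations. One is the regular representation $\lambda$. The other sends a bisection to its characteristic function, viewed as a unitary $\pi(g)\in\Cs(G)$ or $\pi_r(g)\in\Cs_r(G)$. K.~A.~Brix and E.~Scarparo studied both in \cite{BS}. Building on work of A.~Le Boudec and N.~Matte Bon \cite{LBMB}, they gave conditions under which $\lambda$ generates a simple $\Cs$-algebra. They also proved, when orbits have at least three points, that the elements $1-\pi(g)$ span a dense subspace of a hereditary subalgebra of $\Cs(G)$, and that $\pi$ generates $\Cs(G)$ precisely when this algebra has no tracial state. The model case, due to U.~Haagerup and K.~Olesen \cite{HO}, is that Thompson's group $V$ generates the Cuntz algebra $\mathcal O_2$.

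These results lead one to ask which other $\Cs$-algebras such a group can generate, that is, to ask for the ideals of the full group $\Cs$-algebra. Throughout the paper, $G$ is a second countable, minimal, essentially principal and ample groupoid whose unit space is a Cantor set. We write $\A(G)$ for V.~Nekrashevych's alternating full group \cite{Nek}. This is a simple normal subgroup of $[[G]]$, equal to the commutator subgroup in the standard examples.

Our first result says that the two representations above account for all non-trivial simple quotients.

\begin{theorem*}[Theorems~\ref{tri} and~\ref{max}]
Every unitary representation of $\A(G)$ weakly contains the trivial representation, $\pi_r$ or $\lambda$. The simple quotients of $\Cs(\A(G))$ are exactly the following:
\begin{enumerate}
\item[(i)] $\C$;
\item[(ii)] $\Cs_r(G)$, if $\pi_r$ does not weakly contain the trivial representation of $\A(G)$;
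\item[(iii)] $\Cs_r(\A(G))$, if $\A(G)$ is not amenable.
\end{enumerate}
\end{theorem*}

For instance, a simple $\Cs$-algebra generated by a unitary representation of $V$ is isomorphic to $\C$, $\mathcal O_2$ or $\Cs_r(V)$.

The next theorem describes every quotient which does not lie above the reduced $\Cs$-algebra. It applies to $[[G]]$ as well as to $\A(G)$. Its case $k=1$ is a version of the hereditary subalgebra theorem of \cite{BS}. We denote the symmetric group by $\fS_k$.

\begin{theorem*}[Theorems~\ref{inf} and~\ref{structure}]
Let $\A(G)\leq\Lambda\leq[[G]]$ and $Q:=\Lambda/\A(G)$. There are ideals $I_0\supsetneq I_1\supsetneq\cdots$ of $\Cs(\Lambda)$ with the following properties.
\begin{enumerate}
\item[(i)] Every ideal of $\Cs(\Lambda)$ either is contained in $\ker\lambda$ or contains some $I_k$.
\item[(ii)] $\Cs(\Lambda)/I_0=\Cs(Q)$, and for $k\geq1$ the algebra $I_{k-1}/I_k$ is isomorphic to a full hereditary $\Cs$-subalgebra of the fixed point algebra $\Cs(G^k\times Q)^{\fS_k}$.
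\end{enumerate}
\end{theorem*}

In particular, every $\Cs$-norm on $\C[\Lambda]$ dominates the reduced norm. For amenable groupoids we list all ideals of $\Cs(\A(G))$ which are not contained in $\ker\lambda$ (Theorem~\ref{lattice}). Scarparo \cite{Sca} showed that $\A(G)$ is either $\Cs$-simple or amenable. In the second case our list is the entire ideal lattice.

\begin{theorem*}[Corollary~\ref{chain}]
If $\A(G)$ is amenable, then the ideals of $\Cs(\A(G))$ are
\[
\Cs(\A(G))\supsetneq I_0\supsetneq I_1\supsetneq I_2\supsetneq\cdots\supsetneq\{0\},
\]
and $I_{k-1}/I_k$ is stably isomorphic to $(\Cs(G)^{\otimes k})^{\fS_k}$.
\end{theorem*}

This covers the finitely generated simple amenable groups of K.~Juschenko and N.~Monod \cite{JM}.

The closest earlier result is Matte Bon's classification of the confined subgroups of full groups by finite subsets of the unit space \cite{MB}. Our theorems are its counterpart for ideals, with symmetric powers of $\Cs(G)$ in place of finite subsets. Other work treats particular classes of representations: finite factor representations in \cite{DM,DM2}, quasi-regular representations in \cite{KS}, and the regular representation in \cite{BBLS,KP,Ari}. For arbitrary representations, a comparable statement is the theorem of R.~Boutonnet and C.~Houdayer \cite{BH} that weakly mixing representations of lattices in centre-free simple Lie groups of higher rank weakly contain the regular representation.

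Our method is elementary. We attach to a representation a \emph{rank}, which counts how many $3$-cycles with disjoint supports can act non-trivially on a common eigenvector. The resulting picture is modelled on the ideals and the tame representations of the infinite symmetric group \cite{FL,Lie}. Displacing small supports, as we do in Lemma~\ref{displace}, is the idea behind the classical double commutator lemma and behind \cite{LBMB,MB}.

Section~\ref{pre} fixes notation and contains two lemmas on $\A(G)$. In Section~\ref{ranks} we introduce the rank and prove the weak containment results. Section~\ref{finite} is devoted to representations of finite rank. In Section~\ref{ideals} we compute ideal lattices and discuss examples.

\section{Preliminaries}\label{pre}

Ideals of $\Cs$-algebras are closed and two-sided. We put $\omega:=e^{2\pi i/3}$.

\subsection{Ample groupoids}
As in \cite{BS}, an \emph{ample} groupoid is a locally compact Hausdorff \'etale groupoid with totally disconnected unit space. It is \emph{minimal} if all orbits are dense, and \emph{essentially principal} if the interior of the isotropy is the unit space. Recall our standing assumptions on $G$, and let $X:=G^{(0)}$. The algebra $\Cs_r(G)$ is simple \cite[Proposition 4.3.7]{Sims}.

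A point of $X$ is \emph{principal} if its isotropy group is trivial. The principal points form a dense $G_\delta$ set \cite[Proposition 3.6]{Ren}, and orbits are countable. So in any finitely many non-empty open sets we can pick principal points with pairwise distinct orbits.

If $S$ is a bisection and $x\in s(S)$, then $Sx$ is the element of $S$ with source $x$, and $S(x):=r(Sx)$. If two open bisections have a common element with source $x$, then they agree over a neighborhood of $x$.

For a second countable ample groupoid $\cH$, let $\C\cH$ be the $^*$-algebra of locally constant functions with compact support on $\cH$. We need two standard facts.
\begin{enumerate}
\item[(F1)] $\C\cH$ is dense in $\Cs(\cH)$, and every $^*$-homomorphism from $\C\cH$ to a $\Cs$-algebra extends to $\Cs(\cH)$ \cite{CZ}.
\item[(F2)] If $W\subset\cH^{(0)}$ is compact open and meets every orbit, then $\Cs(\cH|_W)=1_W\Cs(\cH)1_W$ \cite{MRW}.
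\end{enumerate}

\subsection{Topological full groups}
The group $[[G]]$ consists of the compact open bisections $g$ with $s(g)=r(g)=X$. It is countable. The \emph{support} of $g$ is the clopen set $\supp g$ of those $x\in X$ for which the arrow $gx$ is not a unit. Elements with disjoint supports commute. If $g\neq1$, then $\{x\mid g(x)\neq x\}$ is open and non-empty, because $G$ is essentially principal.

An \emph{$n$-multisection} is a tuple $M=(M_1,\dots,M_n)$ of compact open bisections with a common source, called the \emph{base}, and with pairwise disjoint ranges, called the \emph{levels}. The union of the levels is $\supp M$. There is a homomorphism
\[
\fS_n\longrightarrow[[G]],\qquad M(\sigma):=\bigcup_iM_{\sigma(i)}M_i^{-1}\cup(X\setminus\supp M).
\]
For $g\in[[G]]$, the multisection $gM:=(gM_i)_i$ satisfies $(gM)(\sigma)=gM(\sigma)g^{-1}$. For a clopen subset $V$ of the base $W$, put $M|_V:=(M_iV)_i$. Then $M(\sigma)=M|_V(\sigma)M|_{W\setminus V}(\sigma)$. If $S$ is a compact open bisection with $r(S)\subset W$, then $MS:=(M_iS)_i$ satisfies $(MS)(\sigma)=M|_{r(S)}(\sigma)$.

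Any $n$ arrows with a common source and distinct ranges lie in an $n$-multisection with arbitrarily small base. Since orbits are dense, we can always add further levels inside a prescribed non-empty open set, at the cost of shrinking the base around a given point.

A $3$-multisection $F$ will be called a \emph{frame}, and we put $c_F:=F((1\,2\,3))$. The \emph{alternating full group} $\A(G)$ is generated by the elements $c_F$. It is normal in $[[G]]$ and contains $M(\sigma)$ whenever $\sigma$ is even.

Statements like the next two are familiar from \cite{Nek,MB}. We include proofs.

\begin{lemma}\label{trans}
Let $\gamma_1,\dots,\gamma_n\in G$ have pairwise distinct sources and pairwise distinct ranges. Every coset of $\A(G)$ in $[[G]]$ has an element containing $\gamma_1,\dots,\gamma_n$. If the sources and ranges lie in an open set $O$, then some element of $\A(G)$ supported in $O$ contains $\gamma_1,\dots,\gamma_n$.
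\end{lemma}

\begin{proof}
We begin with the second assertion. If the $2n$ sources and ranges are all distinct, choose frames $F^i$ with disjoint supports contained in $O$ such that $s(\gamma_i)\in F^i_1$ and $\gamma_i\in F^i_2$. Then $\prod_ic_{F^i}$ has the required properties. In general, write $\gamma_i=\gamma_i'\gamma_i''$, where the points $r(\gamma_i'')\in O$ are distinct and differ from all given sources and ranges, and use the previous case twice.

For the coset of $g_0$, take $h\in\A(G)$ containing the arrows $\gamma_i(g_0s(\gamma_i))^{-1}$. Then $hg_0$ contains every $\gamma_i$.
\end{proof}

\begin{lemma}\label{avoid}
Let $g\in\A(G)$ and let $Z\subset X\setminus\supp g$ be finite. Then $g$ is a product of elements $c_F$ with $Z\cap\supp F=\emptyset$.
\end{lemma}

\begin{proof}
We may assume that $O:=X\setminus\supp g$ is non-empty. Fix a principal point $x\in O$. Let $N$ be the subgroup generated by the $c_F$ with $x\notin\supp F$. Let $L$ be the set of elements $M(\sigma)$, where $\sigma$ is even and $M_1$ contains the unit $x$. We claim that $\A(G)=LN$. Since each $c_F$ has finite order, it is enough to show that $c_Fh\in LN$ for every frame $F$ and every $h=M(\sigma)\in L$.

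Put $y:=h(x)$. If $y\notin\supp F$, then $c_Fh=hc_{h^{-1}F}\in hN$. Otherwise, $y$ is one of the points $F_j(w)$ for some $w$ in the base of $F$. List the distinct points among the $M_i(x)$ and the $F_j(w)$, beginning with $M_1(x),M_2(x),\dots$, and let $K$ be a multisection containing arrows from $x$ to these points, in this order. An arrow in the orbit of $x$ is determined by its source and range. Hence, if the base $V$ of $K$ is small enough, then
\[
K(\sigma)=M|_V(\sigma)\qquad\text{and}\qquad K(\tau)=c_{F|_{V'}}
\]
for a $3$-cycle $\tau$ and a clopen neighborhood $V'$ of $w$. It follows that $h\in K(\sigma)N$, and that $c_F=K(\tau)c_{F'}$ with $y\notin\supp F'$. By the first case, $c_Fh\in K(\tau)hN=K(\tau\sigma)N$. This proves the claim.

Write $g\in M(\sigma)N$ with $M(\sigma)\in L$. As $g$ and $N$ fix $x$, we get $\sigma(1)=1$, so $g\in N$. Thus $g$ is a product of elements $c_F$ whose supports miss a neighborhood $U\subset O$ of $x$. By Lemma~\ref{trans}, there is $h\in\A(G)$ supported in $O$ with $h(Z)\subset U$. Then $g=h^{-1}gh$ is the product of the elements $c_{h^{-1}F}$, whose supports miss $Z$.
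\end{proof}

\subsection{Unitary representations}\label{reps}
From now on, $\Lambda$ is a group with $\A(G)\leq\Lambda\leq[[G]]$, and $Q:=\Lambda/\A(G)$. Representations on Hilbert spaces are unitary and non-zero. A representation of $\Lambda$, on a Hilbert space or in a unital $\Cs$-algebra, is identified with its extension to $\Cs(\Lambda)$. We say that $\rho$ \emph{weakly contains} $\sigma$ if $\ker\rho\subset\ker\sigma$. If a positive definite function is a pointwise limit of vector states of $\rho$, then $\rho$ weakly contains its GNS representation.

The representations $\pi$ and $\pi_r$ send $g$ to $1_g$ in $\Cs(G)$ and $\Cs_r(G)$, respectively. We let $\pi_r^{\otimes j}(g):=\pi_r(g)^{\otimes j}$, in the minimal tensor power. Suppose that $Y_1,\dots,Y_j$ are orbits of principal points. The simple algebra $\Cs_r(G)$ acts faithfully on each $\ell^2(Y_i)$. Therefore $\pi_r^{\otimes j}$ has the same kernel as the permutation representation on $\ell^2(Y_1\times\dots\times Y_j)$.

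For $k\geq0$, the group $\fS_k$ acts on $\Cs(G^k\times Q)$ by permuting the copies of $G$. Let $D_k$ be the fixed point algebra, and define
\[
\Pi_k\colon\Lambda\longrightarrow D_k,\qquad\Pi_k(g):=1_{g\times\dots\times g\times\{g\A(G)\}}.
\]
Thus $\Pi_0$ is the quotient map onto $\Cs(Q)$. If $\Lambda=\A(G)$, then $\Pi_1=\pi$.

\section{The rank of a representation}\label{ranks}

For a frame $F$, let $e_F:=\frac13(1+\bar\omega c_F+\omega c_F^2)$ be the spectral projection of $c_F$ for the eigenvalue $\omega$. The reversed frame $F^-:=(F_1,F_3,F_2)$ has $c_{F^-}=c_F^{-1}$, and
\begin{equation}\label{cyc}
1-c_F=(1-\omega)e_F+(1-\bar\omega)e_{F^-},\qquad(1-c_F)e_F=(1-\omega)e_F.
\end{equation}

A \emph{$k$-frame} is a tuple $\bF=(F^1,\dots,F^k)$ of frames with pairwise disjoint supports. Its base $W_1\times\dots\times W_k$ is the product of their bases, and its support is the union of their supports. We put $e_\bF:=e_{F^1}\cdots e_{F^k}$. A \emph{box} is a product $V=V_1\times\dots\times V_k$ of clopen sets $V_i\subset W_i$, and $\bF|_V:=(F^i|_{V_i})_i$. A \emph{grid} is a partition of the base into boxes obtained by partitioning each $W_i$.

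\begin{definition}
For $k\geq0$, let $J_k$ be the two-sided ideal of $\C[\Lambda]$ generated by the products
\[
(1-c_{F^0})(1-c_{F^1})\cdots(1-c_{F^k}),
\]
where $F^0,\dots,F^k$ are frames with pairwise disjoint supports. Let $I_k$ be its closure in $\Cs(\Lambda)$. The \emph{rank} of a representation $\rho$ of $\Lambda$ is the least $k$ with $\rho(J_k)=0$, and is $\infty$ if there is no such $k$.
\end{definition}

The $J_k$ are non-zero $^*$-ideals, and they decrease with $k$. Moreover, $I_0=\ker\Pi_0$. By \eqref{cyc}, the ideal $J_{k-1}$ is generated by the projections $e_\bF$, where $\bF$ runs over the $k$-frames. The rank of $\rho$ depends only on the restriction of $\rho$ to $\A(G)$.

The next lemma shows that, modulo $J_k$, the projections $e_\bF$ behave like characteristic functions of sets of $k$-point configurations.

\begin{lemma}\label{calc}
Let $\bF$ be a $k$-frame, $k\geq1$, and let $\equiv$ denote congruence modulo $J_k$.
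\begin{enumerate}
\item[(i)] We have $e_\bF\equiv\sum_Ve_{\bF|_V}$ when $V$ runs over a grid. For any boxes $V$ and $V'$, we have $e_{\bF|_V}e_{\bF|_{V'}}\equiv e_{\bF|_{V\cap V'}}$.
\item[(ii)] If $g\in\A(G)$ and $\supp g\cap\supp\bF=\emptyset$, then $ge_\bF\equiv e_\bF$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split the base of one frame $F$ of $\bF$ into two clopen sets, obtaining frames $F'$ and $F''$. Let $f$ be the product of the other $k-1$ projections. For $j=1,2$ we have $(1-c_{F'}^j)(1-c_{F''}^j)f\equiv0$, and hence
\[
(1-c_F^j)f\equiv(1-c_{F'}^j)f+(1-c_{F''}^j)f.
\]
Since $e_F=-\frac13\sum_{j=1}^2\bar\omega^j(1-c_F^j)$, we get $e_Ff\equiv e_{F'}f+e_{F''}f$. Iterating gives the first formula.

The projections attached to restrictions of the $F^i$ all commute, and $e_{F'}e_{F''}f\equiv0$. So distinct boxes of a grid give orthogonal projections modulo $J_k$. The second formula follows by taking a grid in which $V$ and $V'$ are unions of boxes.

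(ii) Let $w=(w_1,\dots,w_k)$ be a point of the base. Apply Lemma~\ref{avoid} to the set of the $3k$ points $F^i_j(w_i)$. It expresses $g$ as a product of elements $c$, each with support disjoint from $\supp\bF|_V$ for all boxes $V$ in some neighborhood of $w$. For such $V$ we have $(1-c)e_{\bF|_V}\equiv0$, and so $ge_{\bF|_V}\equiv e_{\bF|_V}$. By compactness, this holds for all boxes of a fine enough grid. Now use (i).
\end{proof}

\begin{lemma}\label{gen}
Let $\bE$ be a $k$-frame with non-empty base. The ideal $J_{k-1}$ is generated by the projections $e_{\bE|_V}$, where $V$ runs over the boxes. In particular, $J_{k-1}/J_k$ is generated by $e_\bE$ as an ideal of $\C[\Lambda]/J_k$.
\end{lemma}

\begin{proof}
Let $J\subset J_{k-1}$ be the ideal generated by these projections. Take a $k$-frame $\bF$ and a point $w$ of its base. By minimality, there are compact open bisections $T_i$ with $w_i\in s(T_i)$ and with $r(T_i)$ contained in the base of $E^i$. Lemma~\ref{trans} provides $g\in\A(G)$ such that $gF^i_jw_i=E^i_jT_iw_i$ for all $i$ and $j$. For every box $V$ in a small neighborhood of $w$, we then have $gF^i|_{V_i}=E^iT_iV_i$. Thus $ge_{\bF|_V}g^{-1}$ is one of the generators of $J$.

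The same applies after reversing any of the frames $F^i$. By \eqref{cyc} and compactness, $\prod_i(1-c_{F^i|_{V_i}})\in J$ for all boxes $V$ of some grid. Now $c_{F^i}$ is the product of the elements $c_{F^i|_{V_i}}$. In the commutative algebra generated by all these elements, $1-c_{F^i}$ therefore lies in the ideal generated by the $1-c_{F^i|_{V_i}}$. It follows that $\prod_i(1-c_{F^i})\in J$, so $J=J_{k-1}$.

The last assertion holds because $e_{\bE|_V}\equiv e_{\bE|_V}e_\bE$ modulo $J_k$.
\end{proof}

\begin{lemma}\label{displace}
Let $g_1,\dots,g_m\in\Lambda\setminus\{1\}$, $m\geq1$. There is a set of projections $P\in\C[\Lambda]$, each satisfying $Pg_iP=0$ for all $i$, which generates an ideal containing $J_{m-1}$.
\end{lemma}

\begin{proof}
Choose points $x_i$ with pairwise distinct orbits such that $g_i(x_i)\neq x_i$. They have clopen neighborhoods $U_i$ such that the $2m$ sets $U_i$ and $g_i(U_i)$ are pairwise disjoint. Let $M^i$ be a $5$-multisection with non-empty base and support in $U_i$. Put $E^i:=(M^i_1,M^i_2,M^i_3)$ and $\bE:=(E^1,\dots,E^m)$. Given a box $V$, write $F^i:=E^i|_{V_i}$ and define
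\[
P_V:=\prod_{i=1}^me_{F^i}(1-e_{g_iF^i}).
\]
The factors commute, so $P_V$ is a projection. Since $g_ie_{F^i}=e_{g_iF^i}g_i$, we have
\[
P_Vg_iP_V=P_V(1-e_{g_iF^i})e_{g_iF^i}g_iP_V=0.
\]

The element $u_i:=(g_iM^i)((2\,3)(4\,5))$ belongs to $\A(G)$. It conjugates $e_{g_iF^i}$ to $e_{(g_iF^i)^-}$ and commutes with the other $2m-1$ factors of $P_V$. Summing the conjugates of $P_V$ by the $2^m$ products of the $u_i$, we obtain
\[
e_{\bE|_V}\prod_{i=1}^m\bigl(2-e_{g_iF^i}-e_{(g_iF^i)^-}\bigr).
\]
The last product is invertible in $\C[\Lambda]$. So $e_{\bE|_V}$ lies in the ideal generated by $P_V$, and Lemma~\ref{gen} finishes the proof.
\end{proof}

\begin{theorem}\label{inf}
For a representation $\rho$ of $\Lambda$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\rho$ has infinite rank;
\item[(ii)] $\rho$ weakly contains $\lambda$;
\item[(iii)] $\rho$ is injective on $\C[\Lambda]$.
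\end{enumerate}
Thus an ideal of $\Cs(\Lambda)$ either is contained in $\ker\lambda$ or contains some $I_k$, but not both.
\end{theorem}

\begin{proof}
The implications (ii)$\implies$(iii)$\implies$(i) are clear. Assume (i), and let $g_1,\dots,g_m\in\Lambda\setminus\{1\}$. Since $\rho(J_{m-1})\neq0$, one of the projections $P$ of Lemma~\ref{displace} satisfies $\rho(P)\neq0$. A unit vector $\xi$ in the range of $\rho(P)$ has $\langle\rho(g_i)\xi,\xi\rangle=0$ for all $i$. So the characteristic function of $\{1\}$ is a pointwise limit of vector states of $\rho$, and (ii) follows.
\end{proof}

\begin{remark}
Every non-zero two-sided ideal of $\C[\Lambda]$ contains some $J_k$. Indeed, it contains an element $a=1+\sum_{i=1}^m\alpha_ig_i$ with $g_i\neq1$, and hence the projections $P=PaP$ of Lemma~\ref{displace}.
\end{remark}

We now bound representations of finite rank from below.

\begin{proposition}\label{lower}
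Let $\rho$ be a representation of $\Lambda$ of finite rank $k$, and let $1\leq j\leq k$. Then $\rho$ weakly contains $\sigma\otimes\pi_r^{\otimes j}$ for some representation $\sigma$ of $Q$.
\end{proposition}

\begin{proof}
Choose principal points $y_1,\dots,y_j$ with pairwise distinct orbits $Y_1,\dots,Y_j$. Let $U_1^n,\dots,U_j^n$ be disjoint clopen neighborhoods of these points which shrink to them as $n\to\infty$. Let $\bE_n$ be a $k$-frame with non-empty base such that each of its frames is supported in some $U_i^n$, and each $U_i^n$ supports at least one of them. By Lemma~\ref{gen}, $\rho(e_{\bE_n})\neq0$. Pick a unit vector $\xi_n$ in its range. After passing to a subsequence, we may assume that
\[
\varphi(g):=\lim_n\langle\rho(g)\xi_n,\xi_n\rangle
\]
exists for all $g\in\Lambda$.

Let $\Sigma\leq\Lambda$ be the stabilizer of $(y_1,\dots,y_j)$. If $g\notin\Sigma$, then $g(y_i)\notin\{y_1,\dots,y_j\}$ for some $i$, because the orbits are distinct. For large $n$, there is thus a frame $E$ of $\bE_n$ such that $\supp gE$ misses $\supp\bE_n$. The projection $\rho(e_{gE})$ fixes $\rho(g)\xi_n$. It annihilates $\xi_n$, since $e_{gE}e_{\bE_n}\in J_k$. Hence $\varphi(g)=0$.

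If $g\in\Sigma\cap\A(G)$, then $\supp g$ contains no $y_i$, as these points are principal. For large $n$, Lemma~\ref{calc}(ii) gives $\rho(g)\xi_n=\xi_n$. Hence $\varphi(g)=1$.

By Lemma~\ref{trans}, $\A(G)$ is transitive on $Y_1\times\dots\times Y_j$. So this set is $\Lambda/\Sigma$, and $\Sigma/(\Sigma\cap\A(G))=Q$. Consequently, the GNS representation of $\varphi|_\Sigma$ is the restriction of a representation $\sigma$ of $Q$. As $\varphi$ vanishes off $\Sigma$, its GNS representation is
\[
\operatorname{Ind}_\Sigma^\Lambda(\sigma|_\Sigma)\cong\sigma\otimes\ell^2(Y_1\times\dots\times Y_j).
\]
By Section~\ref{reps}, it has the same kernel as $\sigma\otimes\pi_r^{\otimes j}$.
\end{proof}

\begin{theorem}\label{tri}
Every representation of $\Lambda$ weakly contains $\lambda$, or weakly contains $\sigma$ or $\sigma\otimes\pi_r$ for some representation $\sigma$ of $Q$. In particular, every representation of $\A(G)$ weakly contains $\lambda$, $\pi_r$ or the trivial representation.
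\end{theorem}

\begin{proof}
A representation of rank $0$ factors through $Q$. In the other cases, apply Theorem~\ref{inf} or Proposition~\ref{lower} with $j=1$.
\end{proof}

\begin{remark}
Suppose that $\Lambda$ is not $\Cs$-simple. Then $\lambda$ weakly contains a representation which does not weakly contain $\lambda$. Applying Theorem~\ref{tri} and restricting to $\A(G)$, we see that the regular representation of $\A(G)$ weakly contains $\pi_r$ or the trivial representation. In both cases, the stabilizer in $\A(G)$ of a principal point is amenable. This recovers the criterion for $\Cs$-simplicity which underlies \cite{Sca}, without boundaries or confined subgroups.
\end{remark}

\section{Representations of finite rank}\label{finite}

We fix $k\geq1$ and identify $I_{k-1}/I_k$. By Lemma~\ref{gen}, this ideal of $\Cs(\Lambda)/I_k$ is generated by one projection, so the task is to compute the corresponding corner. In this section, $\equiv$ always denotes congruence modulo $J_k$.

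We first need a fact about the alternating group $\fA_6$.

\begin{lemma}\label{six}
Let $\mathfrak j$ be the ideal of $\C[\fA_6]$ generated by the products $(1-c)(1-c')$, where $c$ and $c'$ are disjoint $3$-cycles. Every element of $\C[\fA_6]$ which acts as zero in the permutation representation $\C^6$ belongs to $\mathfrak j$.
\end{lemma}

\begin{proof}
By semisimplicity, it suffices to show that an irreducible representation which annihilates $\mathfrak j$ occurs in $\C^6$. Let $\chi$ be its character. The joint eigenspace on which $c$ and $c'$ both act as $\omega$ is zero, and its dimension is $\frac19(\chi(1)-2\chi(c)+\chi(cc'))$. For the seven irreducible characters of $\fA_6$, the triples $(\chi(1),\chi(c),\chi(cc'))$ are
\[
(1,1,1),\ (5,2,-1),\ (5,-1,2),\ (8,-1,-1),\ (8,-1,-1),\ (9,0,0),\ (10,1,1).
\]
The dimension is $0$ for the first two, which are the constituents of $\C^6$, and $1$ for the others.
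\end{proof}

For distinct $a,b,d\in\{1,\dots,6\}$, let $e_{abd}\in\C[\fA_6]$ be the spectral projection of the cycle $(a\,b\,d)$ for the eigenvalue $\omega$. On $\C^6$, it is the projection onto the line through $\varepsilon_{abd}:=\delta_a+\bar\omega\delta_b+\omega\delta_d$. Choose $\sigma_{abd}\in\fA_6$ sending $(1,2,3)$ to $(a,b,d)$. We have $\varepsilon_{123}=\sum_{a=1}^3\bar\omega^{a-1}\varepsilon_{a45}$. So Lemma~\ref{six} gives
\begin{align}
e_{123}-\sum_{a=1}^3\bar\omega^{a-1}\sigma_{a45}e_{123}&\in\mathfrak j,\label{rel1}\\
e_{abd}e_{123}-\kappa_{abd}\sigma_{abd}e_{123}&\in\mathfrak j,\label{rel2}
\end{align}
for suitable scalars $\kappa_{abd}$.

These relations will be used as follows. Let $K^1,\dots,K^k$ be $6$-multisections with disjoint supports, and extend each $K^i$ linearly to $\C[\fA_6]$. Suppose that $x_i,x_i'\in\C[\fA_6]e_{123}$ and $x_i-x_i'\in\mathfrak j$ for all $i$. Then
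\begin{equation}\label{subst}
K^1(x_1)\cdots K^k(x_k)\equiv K^1(x_1')\cdots K^k(x_k').
\end{equation}
Indeed, change one factor at a time. The difference is a product of commuting factors, one of which lies in $K^i(\mathfrak j)$, while each of the other $k-1$ is a multiple of a projection $K^l(e_{123})$. Such a product lies in $J_k$.

Fix a $(3k+2)$-multisection $M$ with non-empty base $W$, and put
\[
E^i:=(M_{3i-2},M_{3i-1},M_{3i}),\qquad\bE:=(E^1,\dots,E^k),\qquad e:=e_\bE.
\]
For a box $V\subset W^k$, we abbreviate $e_V:=e_{\bE|_V}$. For each $\tau\in\fS_k$, choose $g_\tau\in\A(G)$ such that $g_\tau E^{\tau(i)}=E^i$ for all $i$. We can take $g_\tau=M(\sigma)$, using the last two levels to make $\sigma$ even. Note that
\begin{equation}\label{perm}
g_\tau e_Vg_\tau^{-1}=e_{V_{\tau(1)}\times\dots\times V_{\tau(k)}}.
\end{equation}

Let $\cH:=(G|_W)^k\times Q$. Consider a bisection $S=S_1\times\dots\times S_k\times\{q\}$ of $\cH$, where the $S_i$ are compact open bisections. We say that $g\in\Lambda$ \emph{implements} $S$ if $g\A(G)=q$ and
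\[
gE^i_js(S_i)=E^i_jS_i\qquad\text{for all }1\leq i\leq k,\ 1\leq j\leq3.
\]
In this case $ge_{s(S)}g^{-1}=e_{r(S)}$, and $g$ also implements every smaller bisection of this product form. By Lemma~\ref{trans}, the bisections which can be implemented form a basis of the topology of $\cH$.

\begin{lemma}\label{psi}
There is a $^*$-homomorphism $\psi\colon\C\cH\longrightarrow\C[\Lambda]/J_k$ such that $\psi(1_S)=ge_{s(S)}$ whenever $g$ implements $S$. It satisfies $\psi(1)=e$.
\end{lemma}

\begin{proof}
If $g$ and $g'$ implement a non-empty $S$, then $g^{-1}g'$ belongs to $\A(G)$ and its support misses $\supp\bE|_{s(S)}$. By Lemma~\ref{calc}(ii), the class $t(S)$ of $ge_{s(S)}$ does not depend on $g$. By Lemma~\ref{calc}(i), $t$ is additive under partitions of the factors $S_i$.

Given finitely many implementable bisections, there is one finite family of disjoint product bisections such that each given one is split into members of the family by partitioning its factors. Hence every linear relation among the functions $1_S$ also holds among the $t(S)$. These functions span $\C\cH$, so $1_S\longmapsto t(S)$ extends to a linear map $\psi$.

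If $g$ implements $S$ and $h$ implements $T$, then $gh$ implements $ST$ and $g^{-1}$ implements $S^{-1}$. By Lemma~\ref{calc}(i),
\[
ge_{s(S)}he_{s(T)}=ge_{s(S)}e_{r(T)}h\equiv ge_{s(S)\cap r(T)}h=ghe_{s(ST)}.
\]
Also $(ge_{s(S)})^*=g^{-1}e_{r(S)}$. Therefore $\psi$ is a $^*$-homomorphism. Finally, $1$ implements the unit space $W^k$.
\end{proof}

\begin{lemma}\label{span}
The corner $e(\C[\Lambda]/J_k)e$ is spanned by the elements $\psi(a)g_\tau$, where $a\in\C\cH$ and $\tau\in\fS_k$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the span of these elements. By \eqref{perm}, it is contained in the corner and is invariant under right multiplication by the $e_V$. By Lemma~\ref{calc}(i) and compactness, it is enough to prove the following: for $g\in\Lambda$ and $w\in W^k$, there is a box $V\ni w$ such that $ege_V\in\mathcal T$. We may shrink $V$ around $w$ whenever we wish. Write
\[
F^i:=gE^i|_{V_i},\qquad\bF:=(F^1,\dots,F^k),
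\]
so that $ge_V=e_\bF g$.

We first move most of $\bF$ away from $\bE$. The complement of $\supp\bE$ is open and non-empty. So for small $V$, the frames $F^i$ extend to $6$-multisections $K^i$ with disjoint supports, whose last three levels miss $\supp\bE$. By \eqref{rel1} and \eqref{subst}, $e_\bF$ is congruent to a linear combination of elements $he_\bF$ with $h=\prod_iK^i(\sigma_{a_i45})\in\A(G)$. It suffices to treat each $hg$ in place of $g$. Thus we may assume that the second and third levels of every $F^i$ miss $\supp\bE$. Shrinking $V$, we may also assume that each first level $r(F^i_1)$ is contained in a level of some $E^l$ or misses $\supp\bE$.

If some $\supp E^l$ contains none of these first levels, then $e_{E^l}e_\bF\in J_k$, and $ege_V=ee_\bF g\equiv0$. Otherwise there is $\tau\in\fS_k$ such that, for each $l$, the first level of $F^{\tau(l)}$ is contained in a level $r(E^l_{j(l)})$. Put
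\[
S_l:=(E^l_{j(l)})^{-1}F_1^{\tau(l)},\qquad V':=r(S_1)\times\dots\times r(S_k).
\]
Then $S_l$ is a compact open bisection of $G|_W$ with source $V_{\tau(l)}$. The support of $E^l|_{W\setminus r(S_l)}$ misses $\supp\bF$. Hence the $3$-cycle of this frame fixes $e_\bF$ modulo $J_k$, and
\[
ee_\bF\equiv e_{V'}e_\bF.
\]

The frames $E^lS_l$ and $F^{\tau(l)}$ have the same base. They share the bisection $E^l_{j(l)}S_l=F_1^{\tau(l)}$, and their remaining levels are disjoint. So together they form a $5$-multisection, and these have disjoint supports for different $l$. After shrinking $V$, they extend to $6$-multisections $L^l$ with disjoint supports, which we order so that they begin with $F^{\tau(l)}$. By \eqref{rel2} and \eqref{subst}, there are $\kappa\in\C$ and $h\in\A(G)$ such that
\[
e_{V'}e_\bF\equiv\kappa he_\bF\qquad\text{and}\qquad hF^{\tau(l)}=E^lS_l\quad\text{for all }l.
\]
The second condition says that $hgg_\tau^{-1}$ implements $S:=S_1\times\dots\times S_k\times\{g\A(G)\}$. Using \eqref{perm}, we conclude that
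\[
ege_V\equiv\kappa hge_V=\kappa(hgg_\tau^{-1})e_{s(S)}g_\tau\equiv\kappa\psi(1_S)g_\tau.\qedhere
\]
\end{proof}

We next evaluate $\Pi_k$ on this corner. Let $\alpha$ be the action of $\fS_k$ on $\Cs(G^k\times Q)$, and put $\sym(x):=\sum_{\eta\in\fS_k}\alpha_\eta(x)$. For $f_1,\dots,f_k\in\C G$, we regard $f_1\otimes\dots\otimes f_k$ as a function on $G^k\times\{1\}\subset G^k\times Q$. For a frame $F$, let
\[
v_F:=\tfrac1{\sqrt3}\bigl(1_{F_1}+\bar\omega1_{F_2}+\omega1_{F_3}\bigr)\in\C G.
\]
Then $v_F^*v_F$ is the characteristic function of the base, $v_Fv_F^*=\pi(e_F)$, and $\pi(g)v_F=v_{gF}$.

\begin{lemma}\label{cells}
We have $\Pi_j(J_k)=0$ for $0\leq j\leq k$. If $\bF$ is a $k$-frame and $v_\bF:=v_{F^1}\otimes\dots\otimes v_{F^k}$, then $\Pi_k(e_\bF)=\sym(v_\bF v_\bF^*)$.
\end{lemma}

\begin{proof}
Given frames $F^i$ with disjoint supports, partition $X$ into these supports and their common complement. Let $C$ be a cell of the product partition of $X^j$. Then $1_C$ commutes with every $\Pi_j(c_{F^i})$. If no factor of $C$ is $\supp F^i$, then $\Pi_j(c_{F^i})1_C=1_C$. With $k+1$ frames and $j\leq k$, this happens for some $i$ in each cell, which proves the first assertion.

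With $k$ frames and $j=k$, only the $k!$ cells in which every support appears exactly once contribute to $\Pi_k(e_\bF)$. On such a cell, $\Pi_k(e_{F^i})$ acts as $\pi(e_{F^i})$ in the corresponding coordinate and as the identity in the others. This gives the formula.
\end{proof}

\begin{theorem}\label{structure}
For every $k\geq1$, the representation $\Pi_k$ induces an isomorphism from $I_{k-1}/I_k$ onto a full hereditary $\Cs$-subalgebra of $D_k=\Cs(G^k\times Q)^{\fS_k}$.
\end{theorem}

\begin{proof}
Let $R:=\Cs(\Lambda)/I_k$. By Lemma~\ref{cells}, $\Pi_k$ is defined on $R$. Put
\[
v:=v_\bE,\qquad v_\tau:=\Pi_k(g_\tau)^*v=v_{E^{\tau(1)}}\otimes\dots\otimes v_{E^{\tau(k)}},\qquad p:=\Pi_k(e).
\]
The $v_\tau$ are the $k!$ elements $\alpha_\eta(v)$. They are partial isometries with initial projection $1_{W^k}$ and mutually orthogonal ranges, and $p=\sym(vv^*)=\sum_\tau v_\tau v_\tau^*$. By (F2), we have $\Cs(\cH)=1_{W^k}\Cs(G^k\times Q)1_{W^k}$.

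We first show that $\Pi_k$ maps $eRe$ isomorphically onto $pD_kp$. If $g$ implements $S$, then $\Pi_k(g)v1_{s(S)}=v1_S$. Since $\Pi_k(g)$ is fixed by $\alpha$, Lemma~\ref{cells} gives
\[
\Pi_k(ge_{s(S)})=\sym(\Pi_k(g)v1_{s(S)}v^*)=\sym(v1_Sv^*).
\]
Therefore, for $x=\sum_\tau\psi(a_\tau)g_\tau$ with $a_\tau\in\C\cH$, we have
\begin{equation}\label{fourier}
\Pi_k(x)=\sum_\tau\sym(va_\tau v_\tau^*)\qquad\text{and}\qquad a_\tau=v^*\Pi_k(x)v_\tau.
\end{equation}
By (F1), $\psi$ is contractive as a map from $\Cs(\cH)$ to $R$. So
\[
\|x\|_R\leq\sum_\tau\|a_\tau\|\leq k!\,\|\Pi_k(x)\|.
\]
By Lemma~\ref{span}, these elements $x$ are dense in $eRe$. Hence $\Pi_k$ is injective on $eRe$. On the other hand, every $d\in pD_kp$ satisfies
\[
d=\sym(vv^*d)=\sum_\tau\sym\bigl(v(v^*dv_\tau)v_\tau^*\bigr),
\]
with $v^*dv_\tau\in\Cs(\cH)$. By \eqref{fourier}, $\Pi_k(eRe)$ is dense in $pD_kp$, and hence equal to it.

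By Lemma~\ref{gen}, $I_{k-1}/I_k$ is the ideal of $R$ generated by $e$. The kernel $N$ of $\Pi_k$ on this ideal satisfies $eNe=0$, and so $N=0$. The image $B_k$ is the closed span of the elements $\Pi_k(g)p\Pi_k(h)$ with $g,h\in\Lambda$, and it contains $pD_kp$. Consequently,
\[
B_kD_kB_k\subset\overline{\operatorname{span}}\{\Pi_k(g)pD_kp\Pi_k(h)\mid g,h\in\Lambda\}\subset B_k,
\]
which means that $B_k$ is hereditary.

It remains to see that $p$ is full in $D_k$. Given $x\in X^k$, minimality provides compact open bisections $T_i$ with $x_i\in s(T_i)$ and $r(T_i)\subset W$. Let $d:=\sym(v(1_{T_1}\otimes\dots\otimes1_{T_k}))\in D_k$. Then $d=pd$, and
\[
d^*d=\sym(1_{s(T_1)\times\dots\times s(T_k)})
\]
is a non-negative function on $X^k$ which is positive near $x$. By compactness, a finite sum of such functions is invertible.
\end{proof}

\begin{corollary}\label{upper}
For every $k\geq0$, the representation $\Pi_k$ has rank $k$, and
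\[
I_k=\ker\Pi_0\cap\dots\cap\ker\Pi_k.
\]
Thus a representation of $\Lambda$ fails to weakly contain $\lambda$ if and only if it is weakly contained in $\Pi_0\oplus\dots\oplus\Pi_k$ for some $k$. The equivalence classes of irreducible representations of $\Lambda$ of rank $k$ are in bijection with those of $D_k$.
\end{corollary}

\begin{proof}
We know that $I_0=\ker\Pi_0$. For $k\geq1$, Theorem~\ref{structure} gives $\Pi_k(I_{k-1})\neq0$ and $I_k=I_{k-1}\cap\ker\Pi_k$. The second assertion then follows from Theorem~\ref{inf}. For $k\geq1$, irreducible representations of rank $k$ correspond to irreducible representations of $I_{k-1}/I_k$, and this algebra is Morita equivalent to $D_k$. For $k=0$ the last assertion is clear.
\end{proof}

\section{Ideals of full group \texorpdfstring{$\Cs$}{C*}-algebras}\label{ideals}

In this section $\Lambda=\A(G)$, unless stated otherwise. Then $I_0$ is the kernel of the trivial representation and $D_k=\Cs(G^k)^{\fS_k}$. By Lemma~\ref{trans}, $\A(G)$ covers $G$ in the sense of \cite{BS}, that is, $G$ is the union of the elements of $\A(G)$. We use the following results.
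\begin{enumerate}
\item[(a)] $X$ has a $G$-invariant probability measure if and only if it has an $\A(G)$-invariant one, if and only if $\pi$ weakly contains the trivial representation of $\A(G)$ \cite[Proposition 3.6]{BS}.
\item[(b)] If $\A(G)$ is amenable, then $G$ is amenable \cite[Lemma 5.1]{BS}.
\item[(c)] $\A(G)$ is $\Cs$-simple if and only if it is not amenable \cite{Sca}.
\end{enumerate}

\begin{theorem}\label{max}
The maximal ideals of $\Cs(\A(G))$ are exactly the following:
\begin{enumerate}
\item[(i)] $I_0$, with quotient $\C$;
\item[(ii)] $\ker\pi_r$, with quotient $\Cs_r(G)$, if $\pi_r$ does not weakly contain the trivial representation;
\item[(iii)] $\ker\lambda$, with quotient $\Cs_r(\A(G))$, if $\A(G)$ is not amenable.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{tri}, every proper ideal is contained in $I_0$, $\ker\pi_r$ or $\ker\lambda$. These three ideals are distinct, since the representations have ranks $0$, $1$ and $\infty$. The first is maximal, and (c) decides when the third is.

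If $\pi_r$ weakly contains the trivial representation, then $\ker\pi_r\subsetneq I_0$ is not maximal. Otherwise $\ker\pi_r+I_0$ is the whole algebra, so $1\in\pi_r(I_0)$. Theorem~\ref{structure} with $k=1$ shows that $\pi(I_0)$ is hereditary in $\Cs(G)$. Hence $\pi_r(I_0)$ is hereditary in $\Cs_r(G)$, and it is therefore all of this simple algebra.
\end{proof}

\begin{theorem}\label{lattice}
Suppose that $G$ is amenable, and put $K_k:=\ker\Pi_k$ for $k\geq1$. The proper ideals of $\Cs(\A(G))$ which are not contained in $\ker\lambda$ are
\[
I_0\supsetneq I_1\supsetneq I_2\supsetneq\cdots\qquad\text{and}\qquad K_1\supsetneq K_2\supsetneq\cdots.
\]
We have $K_k\cap I_0=I_k$. If $X$ has a $G$-invariant probability measure, then $K_k=I_k$ for all $k\geq1$. If it does not, then $\dim K_k/I_k=1$ for all $k\geq1$.
\end{theorem}

\begin{proof}
Since $G^k$ is amenable, $\Cs(G^k)=\Cs_r(G^k)$ is the minimal tensor power of $\Cs_r(G)$. So $\Pi_k=\pi_r^{\otimes k}$. Proposition~\ref{lower}, applied to $\Pi_k$, gives $K_k\subset K_j$ for $1\leq j\leq k$. By Corollary~\ref{upper}, we get $K_k\cap I_0=I_k$, and both sequences are strictly decreasing. As $I_0$ has codimension one, $\dim K_k/I_k\leq1$. None of the listed ideals is contained in $\ker\lambda$, by Theorem~\ref{inf}.

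Let $I$ be a proper ideal not contained in $\ker\lambda$. By Theorem~\ref{inf}, it is the kernel of a representation of finite rank $k$. If $k=0$, then $I=I_0$. If $k\geq1$, then $I_k\subset I\subset K_k$ by Proposition~\ref{lower}, so $I$ is $I_k$ or $K_k$.

If there is an invariant probability measure, then $K_k\subset K_1\subset I_0$ by (a), and $K_k=I_k$. Conversely, suppose that $K_k=I_k$ for some $k\geq1$. Then the trivial representation defines a character of $\Pi_k(\Cs(\A(G)))$. Extend it to a state of $\Cs(G^k)$. This state has every $\Pi_k(g)$ in its multiplicative domain, so it is invariant under conjugation by these unitaries. Its restriction to the first copy of $C(X)$ gives an $\A(G)$-invariant probability measure, and (a) applies.
\end{proof}

Together with (c), the next corollary determines the ideals of $\Cs_r(\A(G))$ for every $G$.

\begin{corollary}\label{chain}
If $\A(G)$ is amenable, then the non-zero proper ideals of $\Cs(\A(G))$ are exactly $I_0\supsetneq I_1\supsetneq\cdots$. For $k\geq1$, the algebra $I_{k-1}/I_k$ is simple and stably isomorphic to $(\Cs(G)^{\otimes k})^{\fS_k}$.
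\end{corollary}

\begin{proof}
By (a) and (b), $G$ is amenable and $X$ has a $G$-invariant probability measure. Since $\ker\lambda=0$, Theorem~\ref{lattice} lists all non-zero proper ideals. The stable isomorphism follows from Theorem~\ref{structure} and Brown's theorem \cite{Bro}.
\end{proof}

\begin{example}
Let $\varphi$ be a minimal homeomorphism of the Cantor set $X$, and let $G$ be its transformation groupoid. The group $[[G]]$ is amenable \cite{JM}. Its commutator subgroup is simple \cite{Mat06}, so it equals $\A(G)$. Thus the ideals of $\Cs([[G]]')$ form a chain, and this algebra determines $C(X)\rtimes_\varphi\Z$ up to stable isomorphism.

For $\Lambda=[[G]]$, the group $Q$ is abelian, and $D_k$ is the tensor product of a simple unital $\Cs$-algebra with $C(\widehat Q)$. By Theorems~\ref{inf} and~\ref{structure}, the non-zero primitive ideals of $\Cs([[G]])$ are parametrized by the pairs $(k,\chi)$ with $k\geq0$ and $\chi\in\widehat Q$.
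\end{example}

\begin{example}
Let $G$ be the groupoid of the one-sided full shift on two letters. Then $\A(G)=[[G]]=V$ and $\Cs(G)=\mathcal O_2$, and $G$ is amenable with no invariant probability measure \cite{Mat15}. Hence $\Cs(V)$ has exactly three maximal ideals, with quotients $\C$, $\mathcal O_2$ and $\Cs_r(V)$. A representation of $V$ which is not injective on $\C[V]$ has the same kernel as exactly one of
\[
1,\qquad\pi^{\otimes k},\qquad1\oplus\pi^{\otimes k}\qquad(k\geq1),
\]
where $\pi$ is the representation considered by Haagerup and Olesen.
\end{example}

\begin{example}
The Higman--Thompson group $V_{n,r}$ is the topological full group of an amenable groupoid $G$ with $\Cs(G)=M_r(\mathcal O_n)$, and its commutator subgroup is simple \cite{Mat15}. By Theorem~\ref{max}, $M_r(\mathcal O_n)$ is the only simple quotient of $\Cs(V_{n,r}')$ without a tracial state. Its $K_0$-group, together with the class of the unit, determines $n$ and $\gcd(n-1,r)$. By E.~Pardo's theorem \cite{Par}, these numbers determine $V_{n,r}'$. So two of these simple groups are isomorphic as soon as their full group $\Cs$-algebras are.
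\end{example}

\begin{remark}
When $\Lambda$ is not amenable, we do not classify the ideals contained in $\ker\lambda$. By Theorem~\ref{inf}, they correspond exactly to the $\Cs$-norms on $\C[\Lambda]$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ari} R.~Arimoto, \emph{$\mathrm C^*$-selflessness of groups of homeomorphisms}, arXiv:2609.29399.

\bibitem{BH} R.~Boutonnet and C.~Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 133 (2021), 1--46.

\bibitem{BBLS} K.~A.~Brix, C.~Bruce, K.~Li and E.~Scarparo, \emph{Maximal ideals of reduced group $\mathrm C^*$-algebras and Thompson's groups}, Trans. Amer. Math. Soc.

\bibitem{BS} K.~A.~Brix and E.~Scarparo, \emph{$\mathrm C^*$-simplicity and representations of topological full groups of groupoids}, J. Funct. Anal. 277 (2019), 2981--2996; arXiv:1805.06743.

\bibitem{Bro} L.~G.~Brown, \emph{Stable isomorphism of hereditary subalgebras of $\mathrm C^*$-algebras}, Pacific J. Math. 71 (1977), 335--348.

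\bibitem{CZ} L.~O.~Clark and J.~Zimmerman, \emph{A Steinberg algebra approach to \'etale groupoid $\mathrm C^*$-algebras}, J. Operator Theory 91 (2024).

\bibitem{DM} A.~Dudko and K.~Medynets, \emph{Finite factor representations of Higman--Thompson groups}, Groups Geom. Dyn. 8 (2014), 375--389.

\bibitem{DM2} A.~Dudko and C.~Medynets, \emph{Characters and $\mathrm{II}_1$-factor representations of full groups of Cantor minimal systems}, arXiv:2602.16885.

\bibitem{FL} E.~Formanek and J.~Lawrence, \emph{The group algebra of the infinite symmetric group}, Israel J. Math. 23 (1976), 325--331.

\bibitem{HO} U.~Haagerup and K.~K.~Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. 272 (2017), 4838--4852.

\bibitem{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. (2) 178 (2013), 775--787.

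\bibitem{KS} M.~Kalantar and E.~Scarparo, \emph{Boundary maps, germs and quasi-regular representations}, Adv. Math. 394 (2022), 108130.

\bibitem{KP} D.~Kerr and S.~Petrakos, \emph{Topological full groups and stable rank one}, arXiv:2607.04300.

\bibitem{LBMB} A.~Le Boudec and N.~Matte Bon, \emph{Subgroup dynamics and $\mathrm C^*$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 51 (2018), 557--602.

\bibitem{Lie} A.~Lieberman, \emph{The structure of certain unitary representations of infinite symmetric groups}, Trans. Amer. Math. Soc. 164 (1972), 189--198.

\bibitem{MB} N.~Matte Bon, \emph{Rigidity properties of full groups of pseudogroups over the Cantor set}, arXiv:1801.10133.

\bibitem{Mat06} H.~Matui, \emph{Some remarks on topological full groups of Cantor minimal systems}, Internat. J. Math. 17 (2006), 231--251.

\bibitem{Mat15} H.~Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015), 35--84.

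\bibitem{MRW} P.~S.~Muhly, J.~N.~Renault and D.~P.~Williams, \emph{Equivalence and isomorphism for groupoid $\mathrm C^*$-algebras}, J. Operator Theory 17 (1987), 3--22.

\bibitem{Nek} V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems 39 (2019), 707--732.

\bibitem{Par} E.~Pardo, \emph{The isomorphism problem for Higman--Thompson groups}, J. Algebra 344 (2011), 172--183.

\bibitem{Ren} J.~Renault, \emph{Cartan subalgebras in $\mathrm C^*$-algebras}, Irish Math. Soc. Bull. 61 (2008), 29--63.

\bibitem{Sca} E.~Scarparo, \emph{A dichotomy for topological full groups}, Canad. Math. Bull. 66 (2023); arXiv:2111.13616.

\bibitem{Sims} A.~Sims, \emph{Hausdorff \'etale groupoids and their $\mathrm C^*$-algebras}, arXiv:1710.10897.

\end{thebibliography}
\end{document}
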